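\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\divv{\operatorname{div}}
\def\ind{\operatorname{ind}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Gr{\mathrm{Gr}}
\def\HS{\mathrm{HS}}

\begin{document}

\title[Attractors for flows past obstacles]{Sharp lower bounds of the
attractor dimension for 2D Navier--Stokes equations in domains with obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Navier--Stokes equations in a planar domain with the no-slip
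condition, the classical upper bound for the attractor dimension is linear in
the Grashof number $G$, while the known lower bound has the exponent $2/3$, as
on the torus. We prove that the linear bound is attained by time-independent
forces in suitable smooth bounded domains in the whole range
$S^{1/2}\le G\le S^{3/2}$, where $S=\lambda_1|\Omega|$. In terms of the single
number $\Gr=GS$ this gives attractors of dimension at least $c\,\Gr^{4/5}$, so
the two-thirds law fails in the presence of walls. Up to a logarithm, the same
growth occurs in one fixed domain of finite area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

The dimension of the global attractor is the usual rigorous measure of the
number of degrees of freedom of a viscous flow, see \cite{BV,CF,T} and the
references therein. For two-dimensional periodic flows its growth is governed
by the exponent $2/3$. For flows bounded by rigid walls the correct exponent
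has not been identified, and it was not known whether walls change it at all
for the classical autonomous problem.

We study the system
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_tu+(u,\nabla)u+\nabla p=\nu\Delta u+g,\\
\divv u=0,\quad u|_{\partial\Omega}=0,
\end{array}\right.
\end{equation}
in a domain $\Omega\subset\R^2$ of finite area $|\Omega|$, with a
time-independent force $g\in L^2(\Omega)$. We denote by $\mathscr A$ its global
attractor and by $\lambda_1$ the first eigenvalue of the Stokes operator. The
relevant dimensionless numbers are
$$
G=\frac{\|g\|_{L^2}}{\nu^2\lambda_1},\qquad S=\lambda_1|\Omega|,\qquad
\Gr=GS=\frac{\|g\|_{L^2}|\Omega|}{\nu^2}\,.
$$
The upper bound for the fractal dimension goes back to Constantin, Foias and
Temam \cite{CF,T}. In the form given in \cite{CI} it reads
\begin{equation}\label{upper}
\dim_F\mathscr A\le C\,S^{1/2}G\le C'\,\Gr,
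\end{equation}
and holds in every domain of finite area with absolute constants $C,C'$.

On the torus the enstrophy balance gives the much smaller bound
$C\,\Gr^{2/3}(1+\log\Gr)^{1/3}$, see \cite{CFT}, and Kolmogorov flows produce
attractors of dimension at least $c\,\Gr^{2/3}$, see \cite{Liu}. For the no-slip
condition a growing lower bound was obtained only recently by Kostianko, Ilyin,
Stone and Zelik \cite{KISZ}. Their multi-vortices again give the order
$\Gr^{2/3}$. They show that the upper bound becomes sharp if the force is
measured in $H^{-1}$, and point out that for the usual $L^2$-norm the gap with
\eqref{upper} remains. Observe that $(GS)^{2/3}$ reaches $S^{1/2}G$ only when
$G\lesssim S^{1/2}$.

Our first result shows that the first inequality in \eqref{upper} is sharp far
beyond this threshold.

\begin{theorem}\label{T1}
There are absolute constants $c,C>0$ with the following property. For any
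$\nu>0$, $S_0\ge1$ and $S_0^{1/2}\le G_0\le S_0^{3/2}$ there exist a smooth
bounded connected domain $\Omega$ and a time-independent force
$g\in L^2(\Omega)$ such that $cS_0\le S\le CS_0$, $cG_0\le G\le CG_0$ and
\begin{equation}\label{two}
c\,S^{1/2}G\le\dim_F\mathscr A\le C\,S^{1/2}G.
\end{equation}
In particular, taking $G_0=S_0^{3/2}$, we obtain attractors with arbitrarily
large $\Gr$ for which
\begin{equation}\label{45}
\dim_F\mathscr A\ge c\,\Gr^{4/5}.
\end{equation}
\end{theorem}

The domain in this theorem varies with the parameters. The second result
removes this dependence.

\begin{theorem}\label{T2}
There exist a connected open set $\Omega\subset\R^2$ of finite area and $c>0$
such that for every $\nu>0$ and every sufficiently large $\Gamma$ one can find
a time-independent force with $\Gr\le\Gamma$ and
$$
\dim_F\mathscr A\ge c\,\Gamma^{4/5}(\log\Gamma)^{-8/5}.
$$
\end{theorem}

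Thus the two-thirds law, with any logarithmic correction, does not hold for
\eqref{NS} in the class of domains covered by \eqref{upper}. To the best of our
knowledge, these are the first lower bounds for \eqref{NS} with an exponent
above $2/3$. We do not close the gap entirely. The best exponent of $\Gr$ is
only located in $[4/5,1]$. Moreover, the domain in Theorem~\ref{T2} is unbounded
and has infinitely many holes, and the case of one fixed smooth bounded domain
remains open.

Let us explain the construction. In the known examples the force acts directly
on the small unstable eddies. In ours a weak force accelerates the fluid in a
long narrow channel, and the resulting pressure pushes it through a chamber
filled with tiny obstacles. Their density is chosen so that the flow in the
chamber is a Kolmogorov flow superposed on a uniform stream. The stream carries
the growing waves away, and the main difficulty is to show that many unstable
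eigenvalues are nevertheless present.

For this we use the key estimate of Ilyin, Kostianko and Zelik \cite{IKZ},
which follows an idea of Lieb \cite{Lieb}: the Hilbert--Schmidt norm of
$(1-\Delta)^{-1/2}W(1-\Delta)^{-1/2}$ is controlled by $\|W\|_{L^2}$,
independently of the domain. In \cite{IKZ} it yields collective Sobolev
inequalities and sharp upper bounds for the damped Euler--Bardina equations.
Here it is used for a lower bound. It allows us to compute a trace per unit
area of the linearized problem as if the chamber were the whole plane. We show
that this trace has a singularity in the right half-plane, caused by the
upstream action of the pressure, and that this forces the number of unstable
eigenvalues to be proportional to the area.

The replacement of obstacles by a drag term is due to Cioranescu and Murat
\cite{CM} and, for fluids, to Allaire \cite{Al}. Lemma~\ref{Lkol} is a version
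of the analysis of Meshalkin and Sinai \cite{MS}. The instability mechanism is
related to the absolute and global instabilities of Briggs \cite{Br} and
Kulikovskii \cite{Ku}. Analyticity in a coupling constant has been used for
lower bounds on the number of resonances by Christiansen \cite{Ch}.

The paper is organized as follows. In \S\ref{s2} we reduce the problem to
Brinkman's equations. The model flow in the plane is analyzed in \S\ref{s3}. It
is embedded in a bounded domain in \S\ref{s4}, and its unstable eigenvalues are
counted in \S\ref{s5}. The main theorems are proved in \S\ref{s6}. The two
appendices contain the Hilbert--Schmidt estimate and the homogenization result.

\section{Brinkman's equations and the instability index}\label{s2}

By scaling we may take $\nu=1$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the
norm and the inner product in $L^2$. Let $\mathbf H^1(\Omega)$ be the closure
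in $H^1$ of the smooth solenoidal fields with compact support in $\Omega$, and
let $P_\Omega$ be the orthogonal projection onto their closure in $L^2$. All
fields are extended by zero. In spectral statements the spaces are
complexified.

For a bounded function $M\ge0$ we define $T_{\Omega,M}f=v\in\mathbf H^1(\Omega)$
by
$$
(\nabla v,\nabla\varphi)+(Mv,\varphi)=\langle f,\varphi\rangle,\qquad
\varphi\in\mathbf H^1(\Omega).
$$
A \emph{stationary solution for} $(\Omega,M,g)$ is a solution of
$u=T_{\Omega,M}(g-\divv(u\otimes u))$, that is, of Brinkman's equations
\begin{equation}\label{Br}
(u,\nabla)u-\Delta u+Mu+\nabla p=g,\qquad u\in\mathbf H^1(\Omega).
\end{equation}
The linearized operator $L$ is defined by $(Lv,\varphi)=-\mathfrak a(v,\varphi)$,
where
\begin{equation}\label{form}
\mathfrak a(v,\varphi)=(\nabla v,\nabla\varphi)
+\bigl((u,\nabla)v+(v,\nabla)u+Mv,\varphi\bigr).
\end{equation}
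It has compact resolvent. We denote by $\ind u$ the number of its eigenvalues
with positive real part, counted with algebraic multiplicity. For $M=0$ the
attractor contains the unstable manifold of $u$, so that, see \cite{BV},
\begin{equation}\label{unst}
\dim_F\mathscr A\ge\ind u.
\end{equation}

\begin{lemma}\label{Lstab}
Let $\Omega$ and $\Omega_j$ be open subsets of an open set $D$ of finite area,
and let $T_j:=T_{\Omega_j,0}$ converge to $T:=T_{\Omega,M}$ in the operator norm
on $L^2(D)$. Let $u$ be a stationary solution for $(\Omega,M,g)$. Then there are
$g_j\to g$ in $L^2(D)$ and stationary solutions $u_j$ for $(\Omega_j,0,g_j)$
such that $\ind u_j\ge\ind u$ for all large $j$.
\end{lemma}

\begin{proof}
The embeddings of $H^1_0(D)$ into $L^2$ and $L^4$ are compact, and the operators
$T_j:H^{-1}(D)\to H^1_0(D)$ are uniformly bounded. Since $L^2$ is dense in
$H^{-1}$,
\begin{equation}\label{conv}
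f_j\to f\ \text{in }H^{-1}(D)\quad\Longrightarrow\quad
T_jf_j\rightharpoonup Tf\ \text{in }H^1_0(D).
\end{equation}
Fix a large $\Lambda$. The Galerkin method gives solutions of
$$
u_j=T_j\bigl(g-\Lambda(u_j-u)-\divv(u_j\otimes u_j)\bigr),
$$
and the energy identity bounds them in $H^1$. By \eqref{conv}, any weak limit
$\widetilde u$ solves the same equation with $T$ in place of $T_j$. The
difference $v=\widetilde u-u$ satisfies
$$
\|\nabla v\|^2+\Lambda\|v\|^2\le|((v,\nabla)u,v)|
\le C\|\nabla u\|\,\|v\|\,\|\nabla v\|,
$$
so $v=0$ if $\Lambda$ is large. Hence $u_j\to u$ in $L^2\cap L^4$, and we set
$g_j=g-\Lambda(u_j-u)$.

Let $L_j$ be the linearization at $u_j$. For a large fixed $\sigma$ the operators
$Q_j=(\sigma-L_j)^{-1}P_{\Omega_j}$ are uniformly bounded from $L^2(D)$ to
$H^1_0(D)$. If $f_j\rightharpoonup f$ in $L^2$, then $v_j=Q_jf_j$ solves
$$
v_j=T_j\bigl(f_j-\sigma v_j-\divv(u_j\otimes v_j+v_j\otimes u_j)\bigr).
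$$
By compactness and \eqref{conv}, $v_j\to Qf$ in $L^2$, where
$Q=(\sigma-L)^{-1}P_\Omega$. As $Q$ is compact, it follows that $Q_j\to Q$ in
norm. Therefore each of the finitely many unstable eigenvalues of $L$ persists
with its multiplicity.
\end{proof}

The next statement is proved in Appendix~\ref{sB}.

\begin{proposition}\label{Phom}
Let $\Omega$ be a smooth bounded domain and let $M$ be continuous and positive
on $\overline\Omega$. There are domains $\Omega_j$, each obtained from $\Omega$
by removing finitely many disjoint closed discs, such that
$T_{\Omega_j,0}\to T_{\Omega,M}$ in the operator norm on $L^2(\Omega)$.
\end{proposition}

Since $\lambda_1(\Omega_j)^{-1}=\|T_{\Omega_j,0}\|$, we also have
\begin{equation}\label{lam}
\liminf_{j\to\infty}\lambda_1(\Omega_j)\ge\min M.
\end{equation}
Thus the drag coefficient $M$ is at our disposal.

\section{Instability analysis in the plane}\label{s3}

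Let $z=(x,y)\in\R^2$, $A\ge16$ and
$$
U(y)=A+8\sin y,\qquad M_\infty(y)=\frac{A-8\sin y}{U(y)},\qquad
w(y)=\frac A{U(y)}\,.
$$
For every $\eps$ the field $(U,0)$ satisfies the differential equation in
\eqref{Br} with $g=0$ and
$$
M=M_\infty+\eps W_\infty,\qquad W_\infty=w(y)\cos(x/2),\qquad
p=-Ax-2\eps A\sin(x/2).
$$
Let $L_\infty$ be the linearized operator for $\eps=0$. It is decomposed by the
Bloch waves $e^{ik\cdot z}\sum_nv_ne^{iny}$, where
$k\in\Sigma:=\R\times(-\frac12,\frac12)$ and $(v_n)\in\ell^2(\Z;\C^2)$. We
identify such sequences with periodic functions of $y$.

Put $k^n=(k_1,k_2+n)$. The Leray projection $P(k)$ multiplies $v_n$ by
$I-k^n\otimes k^n/(k^n\cdot k^n)$, where the product is bilinear, so that the
formula is analytic in $k$. On the whole of $\ell^2(\Z;\C^2)$ we define
$$
\mathcal N(k)=-\operatorname{diag}(k^n\cdot k^n)
-P(k)\bigl(8ik_1\sin y+8\cos y\;e_1\otimes e_2+M_\infty\bigr).
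$$
The fibres of $R_\infty(\sigma)=(\sigma-L_\infty)^{-1}P_{\R^2}$ are
$$
R(\sigma,k)=\bigl(\sigma+iAk_1-\mathcal N(k)\bigr)^{-1}P(k).
$$
With $\kappa=(\frac12,0)$, we set for large $\Re\sigma$
\begin{equation}\label{F}
F(\sigma)=\int_\Sigma\Tr\bigl(wR(\sigma,k+\kappa)\,wR(\sigma,k)\bigr)\,dk.
\end{equation}
The aim of this section is to prove that $F$ is singular in the right
half-plane. We begin with the limit $A=\infty$ of $\mathcal N(\kappa)$.

\begin{lemma}\label{Lkol}
Let $\mathcal N_*$ be the operator $\mathcal N(\kappa)$ with $M_\infty$ replaced
by $1$. It has exactly one eigenvalue $\lambda_*$ in the half-plane
$\Re\mu\ge0$, and this eigenvalue is positive and algebraically simple. If
$\Pi_*$ is its Riesz projection, then the diagonal block $n=0$ of
$\Pi_*P(\kappa)$ equals $r_0\,e_2\otimes e_2$ with $r_0\ne0$.
\end{lemma}

\begin{proof}
Let $d_n=n^2+\frac14$. The range of $P(\kappa)$ is invariant, and the spectrum
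on the quotient space consists of the numbers $-d_n$. On the range we use the
Fourier coefficients $\omega_n$ of the vorticity, in terms of which
$$
(\mathcal N_*\omega)_n=-(1+d_n)\omega_n-2b_{n-1}\omega_{n-1}+2b_{n+1}\omega_{n+1},
\qquad b_n=1-d_n^{-1}.
$$
Here $b_0=-3$, $b_{\pm1}=\frac15$ and $0<b_n<1$ for $n\ne0$.

Let $\mathcal N_+$ be the block $n\ge1$. Its diagonal entries do not exceed
$-\frac94$, and its off-diagonal part is skew-symmetric for the inner product
with weights $b_n$. Therefore $q(\mu)=((\mu-\mathcal N_+)^{-1})_{11}$ is
holomorphic for $\Re\mu>-\frac54$, with $\Re q>0$ and $|q|\le1$. The block
$n\le-1$ gives the same function. The Schur complement of these two blocks is
$$
\Phi(\mu)=\mu+\tfrac54-\tfrac{24}5\,q(\mu).
$$
The zeros of $\Phi$ are the fixed points of $\mu\mapsto\frac{24}5q(\mu)-\frac54$,
which is a bounded holomorphic self-map of the half-plane $\Re\mu>-\frac54$. By
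the Schwarz lemma $\Phi$ has at most one zero there, and such a zero is simple.

Taking one more Schur complement, we get $q(0)=(\frac94+4b_1b_2q_2)^{-1}$ with
$0<q_2\le(1+d_2)^{-1}=\frac4{21}$. Hence $q(0)>\frac13$ and $\Phi(0)<0$. Since
$\Phi$ is real on the real axis and $\Phi(+\infty)=+\infty$, it has a zero
$\lambda_*>0$.

Finally, $P(\kappa)$ acts on $v_0$ as $e_2\otimes e_2$. So the block $n=0$ of
$(\mu-\mathcal N_*)^{-1}P(\kappa)$ is $\Phi(\mu)^{-1}e_2\otimes e_2$, and
$r_0=1/\Phi'(\lambda_*)$.
\end{proof}

\begin{proposition}\label{Psing}
If $A$ is large enough, then $F$ has no holomorphic extension to the half-plane
$\Re\sigma>0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Deformation of the contour.} For $\xi\in\Sigma$ let
$$
\eta(\xi)=\tfrac12\min\{|\xi|,\,|\xi+\kappa|,\,\tfrac14\}.
$$
Let $k=(\xi_1-i\tau,\xi_2)$ with $0\le\tau\le\eta(\xi)$. Let $k'$ stand for
either $k$ or $k+\kappa$, and put $\xi'=\Re k'$. Then $\tau\le\frac12|\xi'^n|$
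for all $n$, so that $|k'^n\cdot k'^n|\ge\frac34|\xi'^n|^2$ and $P(k')$ is
uniformly bounded. Consequently,
$$
\mathcal N(k')=-\operatorname{diag}|\xi'^n|^2+\mathcal B,\qquad
\|\mathcal B\|\le C_0(1+|\xi_1'|),
$$
with $C_0$ independent of $A$. By the Neumann series, $R(\sigma,k')$ exists and
is a Hilbert--Schmidt operator whenever
\begin{equation}\label{neu}
\operatorname{dist}\bigl(\sigma+iAk_1',\,(-\infty,-|\xi_1'|^2]\bigr)
\ge2C_0(1+|\xi_1'|).
\end{equation}
This is so if $\Re\sigma+A\tau\ge C_1$, where $C_1$ is an absolute constant, and
in that case $\|R(\sigma,k')\|_\HS^2\le C(1+|\xi_1|)^{-3}$.

Thus \eqref{F} is holomorphic for $\Re\sigma>C_1$. For such $\sigma$, Cauchy's
theorem in $k_1$, applied for each $k_2\ne0$, allows us to integrate over the
contour $k=(\xi_1-i\eta(\xi),\xi_2)$ instead of $\Sigma$. Below $k$ lies on this
contour, and $dk=(1-i\partial_{\xi_1}\eta)\,d\xi$.

\emph{Step 2. Continuation.} The family $\mathcal N(\kappa+k)$ is analytic in
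$(k,A^{-1})$ near the origin. By Lemma~\ref{Lkol}, for small complex $k$ and
large $A$ it has exactly one eigenvalue $\lambda(k)$ in the closed right
half-plane. This eigenvalue is simple and close to $\lambda_*$. Both
$\lambda(k)$ and its Riesz projection $\Pi(k)$ are analytic in $(k,A^{-1})$. Put
$$
\sigma_*=\lambda(0)-iA/2,\qquad\sigma=\sigma_*+\zeta,\qquad
\Re\zeta>-\lambda_*/2,\quad|\Im\zeta|<1,
$$
so that $\Re\sigma>0$.

Where $A\eta\ge C_1$, both resolvents in \eqref{F} are holomorphic in $\zeta$.
On the rest of the contour either $|\xi|<2C_1/A$ or $|\xi+\kappa|<2C_1/A$. Since
$$
\Im(\sigma+iAk_1')=A(\xi_1'-\tfrac12)+O(1),
$$
condition \eqref{neu} holds there as well, except for the factor
$R(\sigma,k+\kappa)$ with $|\xi|<2C_1/A$. For that factor
$\Re(\sigma+iAk_1')>0$, and so, up to a term holomorphic in $\zeta$, it equals
$\Pi(k)P(k+\kappa)/d$, where
$$
d=\zeta+iAk_1-\lambda(k)+\lambda(0).
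$$
Therefore, up to a function holomorphic in the above half-strip, $F$ equals
\begin{equation}\label{F1}
F_1(\zeta)=\int_{|\xi|<2C_1/A}\frac{\gamma(\zeta,k)}d\,dk,\qquad
\gamma=\Tr\bigl(w\Pi(k)P(k+\kappa)\,wR(\sigma,k)\bigr).
\end{equation}
The function $\gamma$ is holomorphic in $\zeta$ and locally bounded, uniformly
in $k$. In the region of integration $\eta=|\xi|/2$, while
$|\lambda(k)-\lambda(0)|\le C|\xi|$ uniformly in $A$. Hence for large $A$
\begin{equation}\label{den}
\Re d\ge\Re\zeta+A|\xi|/4,
\end{equation}
and \eqref{F1} continues $F$ to $\Re\zeta>0$, $|\Im\zeta|<1$. It suffices to
show that $F_1''(\zeta)$ is unbounded as $\zeta\downarrow0$.

\emph{Step 3. The singularity.} By \eqref{den},
$F_1''(\zeta)=2\int\gamma d^{-3}dk+O(|\log\zeta|)$. We replace $k$ by
$\zeta k/A$ and use dominated convergence, which is justified by \eqref{den}.
This gives
$$
\lim_{\zeta\downarrow0}\zeta F_1''(\zeta)=\frac2{A^2}I_A,\qquad
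I_A=\int_{\mathcal C}\frac{\gamma_0(k)\,dk}
{(1+ik_1-A^{-1}\nabla\lambda(0)\cdot k)^3}\,.
$$
Here $\mathcal C=\{(\xi_1-i|\xi|/2,\xi_2):\xi\in\R^2\}$ and
$\gamma_0(k)=\lim_{t\downarrow0}\gamma(0,tk)$.

To compute $\gamma_0$, observe that $P(tk)$ converges in norm to the operator
$P_0(k)$ which acts as $I-k\otimes k/(k\cdot k)$ on $v_0$ and as
$e_1\otimes e_1$ on $v_n$, $n\ne0$. Thus
$$
\gamma_0(k)=\Tr\bigl(w\Pi(0)P(\kappa)\,w\,
(\sigma_*+\operatorname{diag}n^2-\mathcal B_0(k))^{-1}P_0(k)\bigr),
$$
where $\mathcal B_0(k)$ is bounded uniformly in $k\in\mathcal C$ and $A$.

Now let $A\to\infty$. Then $w\to1$, $\Pi(0)\to\Pi_*$ and
$|\Im\sigma_*|\to\infty$. The operator
$\sigma_*(\sigma_*+\operatorname{diag}n^2-\mathcal B_0(k))^{-1}$ is uniformly
bounded and tends to the identity strongly, uniformly in $k$. Since $\Pi(0)$ has
rank one, Lemma~\ref{Lkol} gives, uniformly on $\mathcal C$,
$$
\sigma_*\gamma_0(k)\to\Tr\bigl(\Pi_*P(\kappa)P_0(k)\bigr)
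=c_1-r_0\frac{k_2^2}{k_1^2+k_2^2}\,,
$$
where $c_1$ does not depend on $k$. We integrate first in $k_1$, closing the
contour downwards. The constant $c_1$ contributes nothing, and the only pole
below the contour is $k_1=-i|k_2|$. Hence
$$
\sigma_*I_A\to-r_0\int_\R\frac{\pi|k_2|}{(1+|k_2|)^3}\,dk_2=-\pi r_0\ne0.
$$
So $I_A\ne0$ for large $A$, which completes the proof.
\end{proof}

We fix such an $A$ once and for all. In what follows the constants $c,C$, and
those implied by $O(\cdot)$, do not depend on the parameters $N$, $m$, $\eps$
introduced below.

\section{A stationary flow driven by a weak force}\label{s4}

Let $N$ be a large integer, let $m\ge1$ be an integer, and put $V=mN^4$. We
construct a ring containing $m$ chambers of size $N^2\times N^2$. They are
joined by channels of length of order $N^3$ and minimal width of order $N$.

Let $\rho=mN^3$. In terms of the polar coordinates $(r,\vartheta)$ we set
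$s=\rho\vartheta$ and $y=r-\rho$, and denote by $e_s,e_y$ the corresponding unit
vectors. All functions below are defined for $|s|\le\pi N^3$ and extended with
period $2\pi N^3$. Choose $\beta\in C_0^\infty(-2,2)$ with $0\le\beta\le1$ and
$\beta=1$ on $[-1,1]$. Put
$$
\langle s\rangle=\Bigl(N^4+4N^6\sin^2\frac s{2N^3}\Bigr)^{1/2}\asymp N^2+|s|,
$$
$$
b(s)=\beta(s/N^2)\,N^2+\bigl(1-\beta(s/N^2)\bigr)N^3\langle s\rangle^{-2/3},
\qquad\Omega=\{|y|<b(s)\}.
$$
Then $\Omega$ is a smooth bounded connected domain, and $cN\le b\le N^2$.

Next, let $\Psi\in C^\infty[-1,1]$ be such that $h=\Psi'$ is positive in
$(-1,1)$, vanishes at $\pm1$ and equals $1$ on $[-\frac12,\frac12]$. Let
$\alpha\in C_0^\infty(-\frac12,\frac12)$ satisfy $0\le\alpha\le1$ and $\alpha=1$
on $[-\frac14,\frac14]$. We use two cut-off functions,
$$
a=\alpha(s/N^2)\,\alpha(y/N^2),\qquad a_1=\alpha(4s/N^2)\,\alpha(4y/N^2),
$$
and define the velocity by
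$$
u=\partial_y\psi\,e_s-\frac\rho r\,\partial_s\psi\,e_y,\qquad
\psi=AN^2\,\Psi(y/b(s))-8a\cos y.
$$
This field is solenoidal and vanishes on $\partial\Omega$.

It remains to choose the drag and the pressure. Let $K(s)=A\alpha(s/N^2)$, and
let $\overline K=O(N^{-1})$ be its mean over the period. For $|s|\le N^2$ let
$U_0=Ah(y/N^2)+8a\sin y$. Fix $\theta\in(0,1)$, depending on $N$, so small that
the set $\{|s|\le N^2,\ U_0<\theta\}\cap\Omega$ has area at most $N^2$ per
period. For $|\eps|\le\frac12$ we put
$$
M_\eps=N^{-2}+\frac{K-8a\sin y}{\max\{U_0,\theta\}}+\eps W,\qquad
W=a_1\,w(y)\cos(s/2),
$$
$$
p_\eps=-\int_0^s(K-\overline K)\,ds'-2\eps Aa_1\sin(s/2).
$$
The fraction is understood to be zero for $|s|>N^2$. The pressure is
single-valued. Finally, $g_\eps$ is defined by equation \eqref{Br}.

\begin{proposition}\label{Pflow}
The function $M_\eps$ is continuous on $\overline\Omega$, and
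$$
M_\eps\ge N^{-2},\qquad|\Omega|\le CV,\qquad\|\nabla u\|_{L^\infty}\le C,
\qquad\|g_\eps\|^2\le CmN^2.
$$
\end{proposition}

\begin{proof}
On the support of $a_1$ we have $U_0=U(y)$. Hence $M_\eps-N^{-2}$ is a fraction
with the numerator
$$
K-8a\sin y+\eps Aa_1\cos(s/2)\ge\alpha(s/N^2)(A-8-A/2)\ge0.
$$
The bound for the area follows from $\int\langle s\rangle^{-2/3}ds\le CN$, the
integral being taken over a period. In particular, terms that are $O(N^{-1})$
pointwise contribute at most $CmN^2$ to $\|g_\eps\|^2$. We now work in one
period.

\emph{The chamber $|s|\le N^2$.} Here $b=N^2$ and $\rho/r=1+O(N^{-1})$. The
difference $u-U_0e_s$ is supported in $\operatorname{supp}a$, where $M_\eps$ is
bounded, and it is $O(N^{-2})$ together with its derivatives. Also
$\partial_sU_0=O(N^{-2})$ and $1/r=O(N^{-3})$. Thus $\nabla u=O(1)$, and up to
terms $O(N^{-1})$ we have
$$
(u,\nabla)u=0,\qquad-\Delta u=8a\sin y\,e_s,\qquad
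\nabla p_\eps=-\bigl(K+\eps Aa_1\cos(s/2)\bigr)e_s.
$$
Where $U_0\ge\theta$, the term $M_\eps u$ cancels the sum of these three terms up
to $O(N^{-1})$. Where $U_0<\theta$ we have $g_\eps=O(1)$, and this set has area
at most $N^2$.

\emph{The channel $|s|\ge N^2$.} Here $|b^{(j)}|\le Cb^{1-j}$ for $1\le j\le3$,
and therefore $|\nabla^j\psi|\le CN^2b^{-j}$. Since $b\ge cN$, we have
$\nabla u=O(1)$. Moreover, each of the terms $\Delta u$, $M_\eps u=N^{-2}u$ and
$\nabla p_\eps=\overline K\nabla s$ is $O(N^{-1})$. Only the inertial term
remains.

For $N^2\le|s|\le2N^2$ we have $b\ge cN^{5/3}$ and $|(u,\nabla)u|\le CN^4b^{-3}$.
The integral of the square of the inertial term over this part is at most
$$
C\int N^8b^{-5}ds\le CN^{5/3}.
$$
For $|s|\ge2N^2$ we have $b=N^3\langle s\rangle^{-2/3}\le\langle s\rangle$ and
$|b^{(j)}|\le Cb\langle s\rangle^{-j}$. The components of $u$ along $e_s$ and
$e_y$ are $O(N^2/b)$ and $O(N^2/\langle s\rangle)$, respectively. Differentiation
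in $s$ and in $y$ multiplies these bounds by $\langle s\rangle^{-1}$ and
$b^{-1}$, and $1/r\le C\langle s\rangle^{-1}$. Hence
$|(u,\nabla)u|\le CN^4b^{-2}\langle s\rangle^{-1}$, and the corresponding
integral is at most
$$
C\int N^8b^{-3}\langle s\rangle^{-2}ds=C\int N^{-1}ds\le CN^2.
$$
Summation over the $m$ periods completes the proof.
\end{proof}

\section{Lower bound for the instability index}\label{s5}

The velocity $u$ does not depend on $\eps$, so the linearized operator is
$L_\eps=L_0-\eps P_\Omega W$. We use this formula for all complex $\eps$. For
real $|\eps|\le\frac12$ we denote by $n(\eps)$ the index of $u$ as a stationary
solution for $(\Omega,M_\eps,g_\eps)$.

\begin{theorem}\label{Tind}
There are $N_0$ and $c>0$ such that for all $N\ge N_0$ and $m\ge1$ one can find
$\eps\in[-\frac12,\frac12]$ with $n(\eps)\ge cV$.
\end{theorem}

The proof rests on two lemmas. The standard facts about the trace norm
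$\|\cdot\|_1$ that we use can be found in \cite{Simon}.

\begin{lemma}\label{Lheat}
For all complex $|\eps|\le1$ and all $t>0$,
$$
\|e^{tL_\eps}\|\le e^{Ct},\qquad\|e^{tL_\eps}\|_1\le CVt^{-1}e^{Ct}.
$$
\end{lemma}

\begin{proof}
Since $M_0\ge0$ and $\nabla u$, $W$ are uniformly bounded,
\begin{equation}\label{accr}
\Re(L_\eps v,v)\le-\|\nabla v\|^2+C\|v\|^2.
\end{equation}
This gives the first inequality. The eigenvalues of the Stokes operator satisfy
$\lambda_1+\dots+\lambda_n\ge2\pi n^2/|\Omega|$, see \cite{Il}. By \eqref{accr}
and the Liouville formula for $n$-volumes \cite{T}, the singular values $s_j$ of
$e^{tL_\eps}$ obey
$$
\prod_{j=1}^ns_j\le\prod_{j=1}^ne^{t(C-2\pi(2j-1)/|\Omega|)},\qquad n\ge1.
$$
Such inequalities for products imply the same inequalities for sums. Summing
the geometric progression, we obtain the second inequality.
\end{proof}

Let $R_N(\sigma)=(\sigma-L_0)^{-1}P_\Omega$, regarded as an operator in
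$L^2(\R^2;\C^2)$.

\begin{lemma}\label{Llim}
There is $c_*>0$ such that for every sufficiently large real $\sigma$, and for
every sequence of pairs $(N,m)$ with $N\to\infty$,
$$
V^{-1}\Tr\bigl(WR_N(\sigma)WR_N(\sigma)\bigr)\to c_*F(\sigma).
$$
\end{lemma}

\begin{proof}
We omit $\sigma$ from the notation.

\emph{Step 1. Removal of high frequencies.} By \eqref{accr} the operators
$R_N:H^{-1}(\R^2)\to H^1(\R^2)$ are uniformly bounded. In other words,
$R_N=EB_NE$, where $E=(1-\Delta)^{-1/2}$ and $\|B_N\|\le C$. Let $J$ be the
Fourier projection onto $|\xi|\le\Lambda$. By the cyclicity of the trace and
Lemma~\ref{LHS},
\begin{multline}\label{cut}
\bigl|\Tr\bigl((W-JWJ)R_NWR_N\bigr)\bigr|\\
\le C\|E(W-JWJ)E\|_\HS\|EWE\|_\HS\le C\Lambda^{-1/2}\|W\|^2\le C\Lambda^{-1/2}V.
\end{multline}
Next, let $j_{z,l}=J(\delta_ze_l)\in L^2$ for $l=1,2$. Then
\begin{equation}\label{loc}
\Tr(JWJR_NWR_N)=\int W(z)\,Y_N(z)\,dz,
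\end{equation}
where $Y_N(z)=\sum_l(R_NWR_Nj_{z,l},j_{z,l})$. For fixed $\Lambda$ the functions
$Y_N$ are uniformly bounded. Let $Y_\infty$ be the analogous function built from
$R_\infty$ and $W_\infty$. It has periods $4\pi$ in $x$ and $2\pi$ in $y$.

\emph{Step 2. Local convergence.} Take any points $z_N\in\operatorname{supp}a_1$.
Apply an isometry of the plane which sends the frame $(e_s,e_y)$ at $z_N$ to
$(e_1,e_2)$, and sends $z_N$ to the point of $[0,4\pi)\times[0,2\pi)$ congruent
to its coordinates $(s,y)$. Passing to a subsequence, we may assume that this
point converges and that $a_1(z_N)\to a_*$. After this change of variables the
domains exhaust the plane and, locally uniformly,
$$
u\to(U,0),\qquad\nabla u\to\nabla(U,0),\qquad M_0\to M_\infty,\qquad
W\to a_*W_\infty.
$$

We claim that $R_N\to R_\infty$ strongly. Let $\mathfrak b_N$ and
$\mathfrak b_\infty$ be the corresponding forms \eqref{form} with
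$\sigma(\cdot,\cdot)$ added. For $f\in L^2$ put $v_N=R_Nf$ and $v=R_\infty f$.
Let $v'$ be a smooth solenoidal field with compact support. For large $N$ the
field $\varphi=v_N-v'$ is admissible in both problems, and \eqref{accr} gives
$$
c\|\varphi\|_{H^1}^2\le|\mathfrak b_N(\varphi,\varphi)|
=\bigl|\mathfrak b_\infty(v-v',\varphi)
+(\mathfrak b_\infty-\mathfrak b_N)(v',\varphi)\bigr|.
$$
The right-hand side is at most $(C\|v-v'\|_{H^1}+o(1))\|\varphi\|_{H^1}$. As the
fields $v'$ are dense in $\mathbf H^1(\R^2)$, the claim follows.

Multiplication by $W$ also converges strongly, and the points $z_N$ were
arbitrary. Therefore
$$
Y_N=a_1\,Y_\infty(s,y)+o(1)\quad\text{uniformly on }\operatorname{supp}a_1.
$$

\emph{Step 3. Averaging.} We have $W=a_1W_\infty(s,y)$, the function $a_1$ varies
on the scale $N^2$, and $dz=(1+O(N^{-1}))\,ds\,dy$. Hence the quantity
\eqref{loc}, divided by $V$, tends to $c_2=(\int\alpha(4t)^2dt)^2$ times the mean
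value of $W_\infty Y_\infty$. This mean value is the trace per unit area of
$JW_\infty JR_\infty W_\infty R_\infty$.

Multiplication by $e^{\pm ix/2}$ shifts the Bloch vector by $\pm\kappa$. So, if
$J(k)$ denotes the fibre of $J$, the mean value equals
$$
\frac1{16\pi^2}\sum_\pm\int_\Sigma
\Tr\bigl(J(k)\,w\,J(k\pm\kappa)R(\sigma,k\pm\kappa)\,wR(\sigma,k)\bigr)\,dk.
$$
As $\Lambda\to\infty$, both integrals tend to $F(\sigma)$. This follows from
dominated convergence and the Hilbert--Schmidt bound after \eqref{neu}; for the
lower sign we also shift $k$ and use cyclicity. Together with \eqref{cut} this
proves the lemma with $c_*=c_2/(8\pi^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tind}]
Suppose the contrary. Then there is a sequence of pairs $(N,m)$ with
$N\to\infty$ along which
$$
\delta_N:=V^{-1}\sup_{|\eps|\le1/2}n(\eps)\to0.
$$
Fix $t\ge1$ and put $Z(\eps)=V^{-1}\Tr e^{tL_\eps}$. By Lemma~\ref{Lheat} and the
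Duhamel expansion, $Z$ is holomorphic for $|\eps|<1$, and $|Z|\le Ce^{Ct}$ there.

Let $\eps$ be real, $|\eps|\le\frac12$, and let $\mu_j$ be the eigenvalues of
$L_\eps$. Lidskii's theorem and Weyl's inequality give
\begin{multline*}
V|Z(\eps)|\le\sum_je^{t\Re\mu_j}
\le\sum_{\Re\mu_j\le0}e^{\Re\mu_j}+n(\eps)e^{Ct}\\
\le\|e^{L_\eps}\|_1+n(\eps)e^{Ct}\le V(C+\delta_Ne^{Ct}).
\end{multline*}
By Cauchy's estimates, the Taylor polynomial of $Z$ of degree $\lceil C't\rceil$,
with a sufficiently large constant $C'$, differs from $Z$ by at most $1$ on
$[-\frac12,\frac12]$. Markov's inequality, applied twice to this polynomial,
yields
\begin{equation}\label{mark}
|Z''(0)|\le Ct^4\bigl(1+\delta_Ne^{Ct}\bigr).
\end{equation}

On the other hand, let $\mathcal S(t)=e^{tL_0}P_\Omega$ and, for $t>0$,
$$
\Theta_N(t)=V^{-1}\int_0^t
\Tr\bigl(W\mathcal S(\tau)W\mathcal S(t-\tau)\bigr)\,d\tau.
$$
The second term of the Duhamel expansion and the cyclicity of the trace give
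$Z''(0)=t\,\Theta_N(t)$. Estimating the factor with the larger time in the trace
norm, we see from Lemma~\ref{Lheat} that $|\Theta_N(t)|\le Ce^{Ct}$ for all
$t>0$. The same estimate justifies Fubini's theorem in the identity
$$
\int_0^\infty e^{-\sigma t}\Theta_N(t)\,dt
=V^{-1}\Tr\bigl(WR_N(\sigma)WR_N(\sigma)\bigr),
$$
which holds for large $\sigma$.

Along a subsequence, $\Theta_N\to\Theta$ weakly-$*$ in
$L^\infty_{loc}[0,\infty)$. By \eqref{mark}, $|\Theta(t)|\le C(1+t)^3$, so the
Laplace transform of $\Theta$ is holomorphic for $\Re\sigma>0$. By
Lemma~\ref{Llim} it coincides with $c_*F(\sigma)$ for large real $\sigma$. This
contradicts Proposition~\ref{Psing}.
\end{proof}

\section{Lower bounds for the fractal dimension}\label{s6}

We now return to the Navier--Stokes system. Combining Theorem~\ref{Tind},
Propositions~\ref{Pflow} and~\ref{Phom}, Lemma~\ref{Lstab} and \eqref{lam}, we
obtain the following.

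\begin{corollary}\label{Cor}
For all integers $N\ge N_0$ and $m\ge1$ there exist a smooth bounded connected
domain $\Omega$, a force $g\in L^2(\Omega)$ and a stationary solution $u$ of
\eqref{NS} with $\nu=1$ such that
\begin{equation}\label{four}
|\Omega|\le CmN^4,\quad\lambda_1^{-1}\le2N^2,\quad\|g\|\le Cm^{1/2}N,\quad
\ind u\ge cmN^4.
\end{equation}
\end{corollary}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{unst}, \eqref{upper} and \eqref{four},
$$
cmN^4\le\dim_F\mathscr A\le C|\Omega|^{1/2}\lambda_1^{-1/2}\|g\|\le C'mN^4.
$$
This proves \eqref{two}. It also shows that each of the first three inequalities
in \eqref{four} is two-sided up to constants, so that
$$
S\asymp mN^2,\qquad G\asymp m^{1/2}N^3.
$$
Given $S_0$ and $G_0$, take
$N=\max\{N_0,\lceil G_0^{1/2}S_0^{-1/4}\rceil\}$ and $m=\lceil S_0/N^2\rceil$. The
assumptions give $N^2\asymp G_0S_0^{-1/2}\le S_0$, and therefore $S\asymp S_0$
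and $G\asymp G_0$. For $G_0=S_0^{3/2}$ we have $\Gr\asymp S_0^{5/2}$ and
$\dim_F\mathscr A\asymp S_0^2$, which is \eqref{45}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $k_0\ge3$ with $2^{k_0}\ge N_0$. For $k\ge k_0$ let $O_k$ be the domain from
Corollary~\ref{Cor} with $m=1$ and $N=2^k$, dilated so that $|O_k|=k^{-2}$. The
index and $\Gr$ are invariant under the Navier--Stokes scaling. Hence $O_k$
carries a stationary solution $u_k$ with
\begin{equation}\label{room}
\ind u_k\ge c\,2^{4k},\qquad\|g_k\|\le Ck^22^{5k}.
\end{equation}
We place these domains in a row, at mutual distances at least $1$. We join $O_j$
to $O_{j+1}$ by a channel of width $r_j$ along a smooth arc which meets their
outer boundaries transversally, the arcs being disjoint. Restricting the widths
from the start, we may assume that all sets below lie in a fixed open set $D$ of
finite area.

Let $\Omega^j$ be the union of all the $O_k$ and of the channels with numbers at
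most $j$. Let $\Omega=\bigcup_j\Omega^j$, and write $T^j=T_{\Omega^j,0}$.

The components of $\Omega^{j-1}$ are bounded Lipschitz domains with disjoint
closures. So any weak limit, as $r_j\to0$, of fields from $\mathbf H^1(\Omega^j)$
belongs to $\mathbf H^1(\Omega^{j-1})$. Since $\Omega^{j-1}\subset\Omega^j$ and
the embedding $H^1_0(D)\subset L^2(D)$ is compact, it follows that
$\|T^j-T^{j-1}\|\to0$ as $r_j\to0$. Similarly, $T^j\to T_{\Omega,0}$ in norm as
$j\to\infty$, because $\bigcup_j\mathbf H^1(\Omega^j)$ is dense in
$\mathbf H^1(\Omega)$.

The domain $O_k$ is a component of $\Omega^{k-2}$. Thus $u_k$, extended by zero,
is a stationary solution in $\Omega^{k-2}$ satisfying \eqref{room}. By
Lemma~\ref{Lstab} there is $\delta_k>0$ such that every open $\Omega'\subset D$
with $\|T_{\Omega',0}-T^{k-2}\|<\delta_k$ carries a stationary solution
satisfying \eqref{room} with $2C$ in place of $C$. The number $\delta_k$ depends
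only on the widths $r_j$ with $j\le k-2$. We can therefore choose the widths one
after another so that
$$
\|T^j-T^{j-1}\|<2^{-j}\min_{k\le j+1}\delta_k.
$$
Then $\|T_{\Omega,0}-T^{k-2}\|<\delta_k$ for every $k$. By \eqref{unst}, the
connected set $\Omega$ admits, for each $k$, a force with $\Gr\le Ck^22^{5k}$ and
$\dim_F\mathscr A\ge c\,2^{4k}$. It remains to take the largest $k$ for which
$Ck^22^{5k}\le\Gamma$.
\end{proof}

\begin{remark}
The exponent $4/5$ comes from the inertial term in the last estimate of
Proposition~\ref{Pflow}. The fluid has to be slowed down between the channel and
the chamber, and we pay for this with the force. An improvement of \eqref{45}
along these lines would require a deceleration performed mainly by the pressure.
\end{remark}

\appendix

\section{A Hilbert--Schmidt estimate}\label{sA}

The first inequality below is the trace estimate behind the collective Sobolev
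inequalities of \cite[Appendix A]{IKZ}, see also \cite{Lieb}. We need it for
weights of variable sign and with a frequency cut-off.

\begin{lemma}\label{LHS}
Let $E=(1-\Delta)^{-1/2}$ act in $L^2(\R^2;\C^2)$, and let $J$ be the Fourier
projection onto $|\xi|\le\Lambda$. Then for every scalar $W\in L^2\cap L^\infty$
$$
\|EWE\|_\HS^2\le\frac1{2\pi}\|W\|^2,\qquad
\|E(W-JWJ)E\|_\HS\le C\Lambda^{-1/2}\|W\|.
$$
\end{lemma}

\begin{proof}
Let $\Phi_1,\Phi_2$ be Fourier multipliers with symbols $\phi_1,\phi_2$. On each
of the two components the operator $\Phi_1W\Phi_2$ has the kernel
$(2\pi)^{-1}\phi_1(\xi)\widehat W(\xi-\xi')\phi_2(\xi')$ in Fourier variables. By
the Cauchy--Schwarz inequality and Plancherel's theorem,
$$
\|\Phi_1W\Phi_2\|_\HS^2\le\frac2{(2\pi)^2}\,
\|W\|^2\|\phi_1\|_{L^4}^2\|\phi_2\|_{L^4}^2.
$$
The first claim follows since $\int(1+|\xi|^2)^{-2}d\xi=\pi$. For the second we
write $W-JWJ=(1-J)W+JW(1-J)$ and use that the same integral over $|\xi|>\Lambda$
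does not exceed $\pi\Lambda^{-2}$.
\end{proof}

\section{Approximation of the drag by small obstacles}\label{sB}

For a constant $M$, Proposition~\ref{Phom} is essentially contained in
\cite{Al}. We give a variational proof for variable $M$.

Let $B_t$ denote the disc of radius $t$. For $0<r<1$ and $e\in\R^2$, the minimum
of $\int_{B_1}|\nabla v|^2$ over the solenoidal fields with $v=0$ in $B_r$ and
$v=e$ on $\partial B_1$ equals $\mathrm c(r)|e|^2$, where
\begin{equation}\label{cap}
\mathrm c(r)=4\pi\Bigl(\log\frac1r-\frac{1-r^2}{1+r^2}\Bigr)^{-1}.
\end{equation}
This is the classical Stokes drag of a cylinder inside a coaxial cylinder. It is
found from the stream function $(c_1t+c_2t^{-1}+c_3t\log t+c_4t^3)\sin\vartheta$,
$t=|z|$. The minimum is invariant under dilations.

\begin{proof}[Proof of Proposition \ref{Phom}]
Let $\eta\to0$. Let $Q_i\subset\Omega$ be the squares of side $\eta$ centred at
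points $z_i\in\eta\Z^2$. We define $\Omega_\eta$ by removing the closed discs with
centres $z_i$ and radii $\eta^2r_i$, where $\mathrm c(r_i)=\eta^2M(z_i)$. Note that
$\log(1/r_i)\asymp\eta^{-2}$. Put
$$
\mathcal E(v)=\|\nabla v\|^2+(Mv,v).
$$
It suffices to prove two statements.

(i) If $v_\eta\in\mathbf H^1(\Omega_\eta)$ and $v_\eta\rightharpoonup v$ in $H^1$,
then $\liminf\|\nabla v_\eta\|^2\ge\mathcal E(v)$.

(ii) Every solenoidal $v\in C_0^\infty(\Omega)$ is the weak $H^1$-limit of fields
$v_\eta\in\mathbf H^1(\Omega_\eta)$ with $\|\nabla v_\eta\|^2\to\mathcal E(v)$.

Indeed, let $f_\eta\rightharpoonup f$ in $L^2$. By (i) and (ii), the minimizers of
$\|\nabla v\|^2-2(f_\eta,v)$ over $\mathbf H^1(\Omega_\eta)$ converge weakly in
$H^1$, hence strongly in $L^2$, to the minimizer of $\mathcal E(v)-2(f,v)$ over
$\mathbf H^1(\Omega)$. As $T_{\Omega,M}$ is compact, this is the required
convergence in norm.

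To prove (ii), we change the stream function of $v$ in the disc of radius
$2\eta^2$ about $z_i$. In the disc of radius $\eta^2$ we make it equal to its
Taylor polynomial of degree one, keeping the second derivatives bounded. The
total change of energy is $O(\eta^2)$. In the smaller disc we then replace the
constant field $v(z_i)$ by the minimizer from \eqref{cap}. This adds the energy
$\sum_i\eta^2M(z_i)|v(z_i)|^2$, which tends to $(Mv,v)$. The new fields are
bounded in $H^1$ and coincide with $v$ outside sets of vanishing measure, so they
converge weakly to $v$.

To prove (i), let $E_i=\int_{Q_i}|\nabla v_\eta|^2$ and $\ell=\log(1/\eta)$. Among
the dyadic annuli $t<|z-z_i|<2t$ with $\eta^2\le t\le\eta^{3/2}$ there is one on
which the energy of $v_\eta$ is at most $CE_i/\ell$. Let $\bar v_i$ be the mean of
$v_\eta$ over this annulus. Let $\phi$ be the stream function of
$v_\eta-\bar v_i$ with zero mean over the annulus. Let $\chi$ be a standard
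cut-off equal to $1$ for $|z-z_i|\le t$ and to $0$ for $|z-z_i|\ge2t$.

The field $\bar v_i+\nabla^\perp(\chi\phi)$ is solenoidal, vanishes on the
obstacle, and equals $\bar v_i$ for $|z-z_i|=2t$. Applying the Poincar\'e
inequality twice on the annulus, we get
$$
\mathrm c\Bigl(\frac{\eta^2r_i}{2t}\Bigr)|\bar v_i|^2
\le\int_{|z-z_i|<\eta^{3/2}}|\nabla v_\eta|^2\,dz+\frac{CE_i}\ell\,.
$$
By \eqref{cap}, the coefficient on the left equals $\eta^2M(z_i)(1+o(1))$
uniformly in $i$. Comparing the means over consecutive dyadic annuli, we see that
$\bar v_i$ differs from the mean of $v_\eta$ over $Q_i$ by at most
$C\ell E_i^{1/2}$. Since $\sum_iE_i\le C$ and $v_\eta\to v$ in $L^2$, the sum of
the left-hand sides tends to $(Mv,v)$.

Thus the lower limit of the energy inside the discs $|z-z_i|<\eta^{3/2}$ is at
least $(Mv,v)$. These discs have total area $O(\eta)$, so the lower limit of the
energy outside them is at least $\|\nabla v\|^2$. This proves (i) and the
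proposition.
\end{proof}

\end{document}
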